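\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=25mm]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\DeclareMathOperator{\divg}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tH}{\widetilde H}
\newcommand{\proofheading}[1]{\par\smallskip\noindent\textit{#1.}\ }
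\newcommand{\proofqed}{\unskip\nobreak\hfill\ensuremath{\Box}\par\medskip}
\title{Weak--Strong Uniqueness for Thin Films with a Moving Contact Line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove weak--strong uniqueness for the thin-film equation with linear
mobility, in every dimension and for both zero and nonzero contact angle.
A weak solution satisfying the energy inequality agrees with a classical
solution of the free-boundary problem for as long as the latter exists and
its contact line is nondegenerate. Nothing is assumed about the support of
the weak solution. In one dimension and for zero contact angle, it follows
that such weak solutions are unique and smooth on their support for a short
time, for every smooth nondegenerate droplet. The proof adapts the distance
between solutions on different domains that is used for liquids under the
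Taylor sign condition. The terms supported between the two contact lines
are controlled by a compatibility identity and a weighted Hardy-type
estimate. We also construct global dissipative solutions for every contact
angle, and prove that the minimizing movement scheme converges to the
classical solution with order one in the time step.
\end{abstract}

\section{Introduction}

\subsection{The free-boundary problem}

Let $h(t,x)\geq0$ be the height of a liquid film over $\R^d$, $d\geq1$.
Let $\Omega_t=\{h(t,\cdot)>0\}$ be the wetted region and let
$\Gamma_t=\partial\Omega_t$ be the contact line, with outer unit normal $n$.
The thin-film equation with linear mobility is
\begin{equation}\label{eq:TF}
 \partial_th+\divg(h\nabla\Delta h)=0\qquad\text{in }\Omega_t.
\end{equation}
For $d=1$ it is the lubrication limit of Hele-Shaw flow \cite{GO,KM}.
For a fixed constant $\theta\geq0$, the boundary conditions are
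\begin{equation}\label{eq:BC}
 h=0\ \text{ and }\ |\nabla h|=\theta\ \text{ on }\Gamma_t,
 \qquad\Gamma_t\text{ has normal velocity }\nabla\Delta h\cdot n.
\end{equation}
The case $\theta=0$ is called complete wetting, and the case $\theta>0$
partial wetting. In complete wetting we call the contact line
nondegenerate if
\begin{equation}\label{eq:ND}
 \Delta h\geq c>0\qquad\text{on }\Gamma_t,
\end{equation}
that is, if $h$ vanishes exactly to second order. This condition will play
the part of the Taylor sign condition. Writing $\chi_h=\mathbf1_{\{h>0\}}$,
smooth solutions dissipate the energy
\[
 E(h)=\int_{\R^d}\frac12|\nabla h|^2+\frac{\theta^2}{2}\chi_h\,dx
\]
at the rate $\int h|\nabla\Delta h|^2\,dx$.

There are two existence theories for this problem. Weak solutions are
obtained by compactness and are global in time, but their contact line has
no known regularity. Classical solutions are obtained after fixing the
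domain by a change of variables, and they are unique among solutions for
which that change of variables is available. Equation \eqref{eq:TF} has no
comparison principle, and the uniqueness of its weak solutions is a
long-standing open question. It has not been known whether the two theories
produce the same solution, even for a short time and from a general smooth
droplet. We prove that they do.

\subsection{Solution classes and the main results}

\begin{definition}\label{def:classical}
A function $H$ is a classical solution on $[0,T]$ if the sets
$\Omega_t=\{H(t,\cdot)>0\}$ are bounded, have smooth boundaries and depend
smoothly on $t\in[0,T]$, if $H$ is $C^\infty$ on
$\bigcup_t\{t\}\times\overline{\Omega_t}$ and zero elsewhere, and if
\eqref{eq:TF} and \eqref{eq:BC} hold. When $\theta=0$ we also require
\eqref{eq:ND}.
\end{definition}

From now on $\Omega_t$ and $\Gamma_t$ refer to the classical solution. The
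states of a weak solution belong to
\[
 \cX=\{f\in H^1(\R^d)\cap L^1(\R^d):\ f\geq0,\ E(f)<\infty\}.
\]
For a smooth, compactly supported vector field $V$, set
\[
 A_V=\nabla V+(\nabla V)^T+(\divg V)I,\qquad B_V=\Delta\divg V,\qquad
 K_V=\|A_V\|_{L^\infty}+\|\divg V\|_{L^\infty},
\]
and define the first variation of the energy by
\begin{equation}\label{eq:T}
 \cT(f;V)=\frac12\int_{\R^d}-\nabla f\cdot A_V\nabla f+B_Vf^2
 +\theta^2\chi_f\divg V\,dx.
\end{equation}
If $f$ is smooth up to the smooth boundary of $\{f>0\}$, then integration
by parts gives
\[
 \cT(f;V)=-\int_{\{f>0\}}f\nabla\Delta f\cdot V\,dx
 +\frac12\int_{\partial\{f>0\}}(\theta^2-|\nabla f|^2)\,V\cdot n\,dS.
\]
Thus $\cT$ records both the flux and the contact angle.

\begin{definition}\label{def:weak}
Let $h_0\in\cX$. Suppose that $h\in C([0,T];L^1)\cap L^\infty(0,T;H^1)$,
$h\geq0$, $h(0)=h_0$, that $\int_0^T\!\!\int h|v|^2<\infty$, and that
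\begin{equation}\label{eq:cont}
 \partial_th+\divg(hv)=0\qquad\text{in }\cD'((0,T)\times\R^d).
\end{equation}
(i) We call $h$ a weak solution if, for every
$V\in C_c^\infty([0,T]\times\R^d;\R^d)$ and almost every $t$,
\begin{equation}\label{eq:weak}
 E(h(t))+\int_0^t\!\!\int h|v|^2\leq E(h_0),\qquad
 \int hv\cdot V\,dx=-\cT(h(t);V(t)).
\end{equation}
(ii) We call $h$ a dissipative solution if there is a bounded measurable
function $e(t)\geq0$ such that, for every such $V$ and almost every $t$,
\begin{equation}\label{eq:diss}
 E(h(t))+e(t)+\frac12\int_0^t\!\!\int h|v|^2
 \leq E(h_0)+\int_0^t\Bigl(\cT(h;V)+\frac12\int h|V|^2+K_V\,e\Bigr)ds.
\end{equation}
\end{definition}

A weak solution is dissipative with $e=0$, because
$-\frac12|v|^2\leq\frac12|V|^2-v\cdot V$. For $\theta=0$, the second
relation in \eqref{eq:weak} is the usual weak form of the flux; compare
\cite{DGG}. For $d=1$, Lemma~\ref{lem:1d} derives it from the contact angle
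condition at almost every time. In particular, our class contains the
zero-angle solutions of \cite{BBD,BP,Be} that satisfy the energy inequality.

We next define the distance between $f\in\cX$ and $H(t)$. If $\theta=0$, put
\begin{equation}\label{eq:E0}
 \cE(t,f)=\|f-H\|_{H^1(\R^d)}^2+\int_{\R^d\setminus\Omega_t}f\,dx.
\end{equation}
If $\theta>0$, fix $\tH\in C^\infty([0,T]\times\R^d)$ with $\tH=H$ on
$\overline{\Omega_t}$, $\tH<0$ outside $\overline{\Omega_t}$, and $\tH=-1$
for large $|x|$. Then $|\tH|$ is comparable to
$\min\{\operatorname{dist}(x,\Gamma_t),1\}$. Put
\begin{equation}\label{eq:E1}
 \cE(t,f)=\int_{\{f>0\}}|\nabla f-\nabla\tH|^2+\int_{\R^d}(f-H)^2
 +2\int_{\R^d\setminus\Omega_t}f|\tH|
 +\int_{\{f>0\}\triangle\Omega_t}|\tH|.
\end{equation}
The last integral measures the squared separation of the two contact lines.
Our main result is the following.

\begin{theorem}[Weak--strong uniqueness and stability]\label{thm:main}
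Let $d\geq1$ and $\theta\geq0$. Let $H$ be a classical solution on $[0,T]$,
and let $h$ be a dissipative solution with $\int h_0\leq M$. There is a
constant $C$, depending only on $H$, its extension, $T$ and $M$, such that
for almost every $t\in[0,T]$,
\begin{equation}\label{eq:main}
 \cE(t,h(t))+e(t)+\int_0^t\!\!\int_{\Omega_s}h|v-\nabla\Delta H|^2\,dx\,ds
 \leq C\,\cE(0,h_0).
\end{equation}
In particular, if $h_0=H(0)$, then $h=H$ on $[0,T]$.
\end{theorem}

In one dimension the local classical theory is available, and the
conclusion becomes unconditional.

\begin{corollary}\label{cor:1d}
Let $d=1$ and $\theta=0$. Suppose that $h_0$ is smooth on $[a,b]$, positive
in $(a,b)$ and zero elsewhere, with $h_0'=0$ and $h_0''>0$ at $a$ and $b$.
Then there is $T>0$ such that exactly one dissipative solution exists on
$[0,T]$, and it is classical.
\end{corollary}

For such data the contact points of every weak solution therefore move
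with the velocity $h_{xxx}$. For instance, the support recedes on the left
if $h_0'''(a+)>0$. In any dimension, Theorem~\ref{thm:main} applies to the
global solutions of Seis \cite{Seis} near the self-similar droplet,
restarted at any positive time. For these data it gives uniqueness for all
time.

Our second result concerns the scheme that Otto \cite{Otto} used for this
equation. Given $\tau>0$, choose successively
\begin{equation}\label{eq:JKO}
 h_{k+1}\in\operatorname{argmin}\Bigl\{E(f)+\frac1{2\tau}W_2^2(f,h_k):\
 f\in\cX,\ \int f=\int h_0\Bigr\},
\end{equation}
where $W_2$ is the quadratic Wasserstein distance. Set $h^\tau(t)=h_k$ for
$k\tau\leq t<(k+1)\tau$.

\begin{theorem}[Minimizing movements]\label{thm:JKO}
Let $d\geq1$, $\theta\geq0$, and let $h_0\in\cX$ satisfy
$0<\int h_0\leq M$ and $\int|x|^2h_0<\infty$.\\
(i) Minimizers in \eqref{eq:JKO} exist. Along a sequence $\tau\to0$,
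$h^\tau(t)$ converges in $L^1$ for every $t\geq0$, and the limit is a
dissipative solution on every interval $[0,T]$.\\
(ii) If $H$ is a classical solution on $[0,T]$, then for all small $\tau$
and every choice of minimizers,
\[
 \max_{k\tau\leq T}\cE(k\tau,h_k)\leq C\bigl(\cE(0,h_0)+\tau^2\bigr).
\]
The constant and the threshold for $\tau$ depend on the same quantities as
in Theorem~\ref{thm:main}. In particular,
$\|h_k-H(k\tau)\|_{H^1}\leq C\tau$ if $\theta=0$ and $h_0=H(0)$.
\end{theorem}

\paragraph{Comments on the scope.}
Section~\ref{sub:green} extends the weak--strong estimate to Greenspan's
slip model, whose mobility also has a simple zero. We do not treat the
mobilities $h^p$ with $p\neq1$, which include Navier slip. We also make no
claim about uniqueness for arbitrary data in $\cX$, or after the classical
solution has broken down.

\subsection{Related work}

Bernis and Friedman \cite{BF} constructed nonnegative weak solutions in one
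dimension. Their notion does not fix the contact angle, and it does not
determine the solution \cite{BBD}. Solutions with zero contact angle were
obtained by Beretta, Bertsch and Dal Passo \cite{BBD}, Bertozzi and Pugh
\cite{BP}, and Bernis \cite{Be}, and in higher dimensions by Dal Passo,
Garcke and Gr\"un \cite{DGG}. Otto \cite{Otto} treated partial wetting for
$d=1$ by means of \eqref{eq:JKO}. Matthes, McCann and Savar\'e \cite{MMS}
used the same scheme for complete wetting in all dimensions. These
constructions converge along subsequences. The contraction and error
estimates of \cite{AGS} are not available, since the Dirichlet energy is
not displacement convex \cite{CS}.

The classical theory for complete wetting is due to Giacomelli, Kn\"upfer
and Otto \cite{GKO} and to Giacomelli and Kn\"upfer \cite{GK}. Gnann
\cite{Gn} and Seis \cite{Seis} studied solutions near the self-similar
droplet. Kn\"upfer and Masmoudi \cite{KM} treated partial wetting in one
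dimension. John \cite{John} proved uniqueness in any dimension within a
class of small Lipschitz perturbations of a stationary profile, after a
hodograph transformation. In all of these works, both competitors belong to
the regular class.

The closest results for general weak solutions concern the explicit
self-similar droplet. Carrillo and Toscani \cite{CT} proved convergence to
it by an entropy method, and Majdoub, Masmoudi and Tayachi \cite{MMT} proved
uniqueness for a Dirac mass as initial datum. Carlen and Ulusoy \cite{CU}
and Matthes, McCann and Savar\'e \cite{MMS} used the energy relative to this
droplet. Our functional $\cH$ below is of the same type when $H$ is
self-similar. We know of no earlier result that identifies weak solutions
with a general classical solution having a moving contact line.

Our starting point is the distance estimate of Luo and Zhang
\cite[Section~3]{LZ} for compressible liquids, which builds on
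\cite{IT,IPTT}. Relative energies for Korteweg fluids and their
high-friction limits were developed in \cite{GLT,GT}, with a reference
solution that is smooth on the whole domain. Weighted volume errors appear
in the work of Fischer and Hensel \cite{FH} on two-phase flow. The form of
\eqref{eq:diss} follows De Giorgi's inequality for gradient flows
\cite{AGS}, and we treat the defect $e$ as in the energy-variational
solutions of \cite{EL}.

\subsection{Technical difficulties and main ideas}

\paragraph{Distances on different domains.}
Suppose first that $\theta=0$. Since $\Delta H$ jumps across $\Gamma_t$, the
time derivative of $\|\nabla(h-H)\|_{L^2}^2$ contains the flux of $h$ through
$\Gamma_t$. This term is not quadratic in $h-H$, and for a weak solution it
has no trace bound.

In \cite{LZ}, two liquids are compared in the original Eulerian variables.
A boundary term involving the Taylor coefficient is added to the bulk
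distance. It cancels the flux and controls the separation of the two
surfaces. We use a volume form of this device, which needs no regularity of
the second boundary. We extend the pressure $q=-\Delta H$ smoothly across
$\Gamma_t$ and subtract $\int qh$ from the energy. By \eqref{eq:ND}, the
extension can be taken negative on the dry region. It then penalizes all the
mass that $h$ places there.

\paragraph{The compatibility identity.}
The estimate in \cite{LZ} closes because differentiating the boundary
condition along the flow shows that a dangerous coefficient vanishes on the
boundary. The same mechanism is needed here when $\theta>0$. The growth of
the relative energy contains an integral over $\{h>0\}\triangle\Omega_t$,
which is a priori linear in the separation of the contact lines. Its
integrand on $\Gamma_t$ is a multiple of the material derivative of
$|\nabla H|^2$. It therefore vanishes, and the integral is quadratic.

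\paragraph{The sign in partial wetting.}
For $\theta>0$, the analogue of the Taylor term is
$\frac12\int(\chi_h-\chi_H)(\theta^2-|\nabla\tH|^2)$. It has the wrong sign
even for a stationary droplet. We show that it is of lower order. A
Hardy-type identity bounds it by a small multiple of the distance plus a
weak norm of $h-H$. That norm is in turn controlled by the relative
dissipation.

\paragraph{The discrete evolution.}
In \eqref{eq:JKO} we use as a competitor the previous state transported by
the classical velocity. This transport moves $H$ exactly, so it causes no
consistency error. The remaining error is $O(\tau^3)$ in each step.

\subsection{Outline of the proof}

Section~\ref{sec:prel} records the transport identities and introduces the
weak norm. Section~\ref{sec:dist} proves the distance estimates at a fixed
time. Section~\ref{sec:uniq} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:1d}. Section~\ref{sec:JKO} proves Theorem~\ref{thm:JKO}.

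Integrals without a domain are taken over $\R^d$. The constants $c,C>0$ may
depend on the classical solution, its extension and $T$, but not on $t$ or
on the state being compared with it. In Sections~\ref{sec:uniq}
and~\ref{sec:JKO} they may also depend on $M$.

\section{Preliminaries}\label{sec:prel}

\subsection{Transport and the first variation}

For $V\in C_c^\infty([0,T]\times\R^d;\R^d)$, let $\Phi_{t,s}$ be the flow of
$V$ from time $s$ to time $t$. We write $\Phi_\#f$ for the push-forward of
the density $f$.

\begin{lemma}\label{lem:transport}
Let $f\in\cX$ and $f_t=(\Phi_{t,s})_\#f$. Then $f_t\in\cX$, and
\[
 \frac d{dt}E(f_t)=\cT(f_t;V(t)),\qquad
 \Bigl|\frac{d^2}{dt^2}E(f_t)\Bigr|\leq C_V\bigl(E(f)+\|f\|_{L^2}^2\bigr).
\]
\end{lemma}
\proofheading{Proof}Let $\Phi=\Phi_{t,s}$ and $J=\det\nabla\Phi$. Since
$f_t\circ\Phi=f/J$,
\[
 E(f_t)=\int\Bigl(\frac12\bigl|(\nabla\Phi)^{-T}\nabla(f/J)\bigr|^2
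 +\frac{\theta^2}2\chi_f\Bigr)J\,dx.
\]
The coefficients are smooth in $t$ with bounded derivatives, which gives the
second assertion. The derivative at $t=s$ is
\[
 \int-\nabla f\cdot(\nabla V)\nabla f-\nabla f\cdot\nabla(f\divg V)
 +\frac12\bigl(|\nabla f|^2+\theta^2\chi_f\bigr)\divg V\,dx.
\]
One integration by parts turns this into \eqref{eq:T}. The group property of
the flow gives the formula at the other times. \proofqed

\subsection{Extension of the pressure and compatibility}\label{sub:ext}

Fix a classical solution $H$. We choose $q\in C^\infty([0,T]\times\R^d)$,
constant for large $|x|$, with $q=-\Delta H$ in $\Omega_t$. If $\theta>0$,
take $q=-\Delta\tH$. If $\theta=0$, take any smooth extension of $-\Delta H$
and interpolate it to the constant $-1$ in a thin exterior collar of
$\Gamma_t$. By \eqref{eq:ND} we may then assume
\begin{equation}\label{eq:qneg}
 q\leq-c\qquad\text{on }\R^d\setminus\Omega_t\qquad(\theta=0).
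\end{equation}
Unless stated otherwise, we henceforth use
\[
 V=-\nabla q,\qquad D_t=\partial_t+V\cdot\nabla,\qquad A=A_V,\qquad B=B_V.
\]
By \eqref{eq:TF} and \eqref{eq:BC}, the flow of $V$ carries $\Gamma_s$ to
$\Gamma_t$, and $H(t)=(\Phi_{t,s})_\#H(s)$. Define
\[
 \cF(t,f)=E(f)-\int qf,\qquad\cR(t,f)=\cT(f;V)-\int fD_tq.
\]
Lemma~\ref{lem:transport} shows that
\begin{equation}\label{eq:FR}
 \frac d{dt}\cF(t,f_t)=\cR(t,f_t)\qquad\text{if }f_t=(\Phi_{t,s})_\#f,
\end{equation}
and this applies in particular to $f_t=H(t)$. The relative energy is
\[
 \cH(t,f)=\cF(t,f)-\cF(t,H(t)).
\]

\begin{lemma}[Compatibility identities]\label{lem:compat}
We have
\begin{align}
 D_tq&=\divg(A\nabla H)+BH&&\text{in }\Omega_t,\label{eq:c1}\\
 0&=\nabla H\cdot A\nabla H+\theta^2\divg V&&\text{on }\Gamma_t.\label{eq:c2}
\end{align}
\end{lemma}
\proofheading{Proof}For every smooth $g$, the product rule gives
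\[
 \Delta\divg(gV)=V\cdot\nabla\Delta g+\divg(A\nabla g)+Bg.
\]
In $\Omega_t$ we have $\partial_tq=\Delta\divg(HV)$ and
$V\cdot\nabla\Delta H=-V\cdot\nabla q$. This proves \eqref{eq:c1}.

Next, take the gradient of $D_tH=-H\divg V$ and use $H=0$ on $\Gamma_t$.
On $\Gamma_t$ this gives
\[
 \tfrac12D_t|\nabla H|^2=-|\nabla H|^2\divg V-\nabla H\cdot(\nabla V)\nabla H.
\]
The left side is zero, since $|\nabla H|=\theta$ on $\Gamma_t$ and $D_t$ is
tangent to the moving boundary. The right side is $-\frac12$ times the
expression in \eqref{eq:c2}. \proofqed

\subsection{A weak norm}

For $f\in\cX$ write $u=f-H(t)$, and set
\[
 \cN(t,f)=\sup\Bigl\{\int u\,(\varphi\circ\Phi_{0,t})\,dx:\
 \|\varphi\|_{W^{1,\infty}}\leq1\Bigr\}.
\]
The flow is uniformly bi-Lipschitz, so
$|\int u\varphi|\leq C\|\varphi\|_{W^{1,\infty}}\cN$ for all $\varphi$.
Since $H$ is transported by the flow,
\begin{equation}\label{eq:Ninv}
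 \cN(t,(\Phi_{t,s})_\#f)=\cN(s,f).
\end{equation}

\begin{lemma}\label{lem:N}
(i) If $\int f\leq M$, then $\cN^2\leq C(1+M)\cE$.\\
(ii) For $\zeta\in W^{1,\infty}$ and $0<\ell<1$,
\[
 \|\zeta u\|_{L^2}^2\leq C\ell^2\|\nabla(\zeta u)\|_{L^2}^2
 +C_\ell\|\zeta\|_{W^{1,\infty}}^2\,\cN^2.
\]
(iii) If $(h,v)$ satisfies \eqref{eq:cont} as in Definition~\ref{def:weak},
then $t\mapsto\cN(t,h(t))$ is absolutely continuous, and
$|\frac d{dt}\cN|\leq C\int h|v-V|$.
\end{lemma}
\proofheading{Proof}(i) Take a ball outside which $H=0$, and also $\tH=-1$ if
$\theta>0$. The $L^1$ norm of $u$ is at most $C\cE^{1/2}$ in this ball, and
at most $\min\{M,\cE\}$ outside it.

(ii) Let $k_\ell$ be a standard even mollifier. We have
$\|\zeta u-k_\ell*(\zeta u)\|_{L^2}\leq C\ell\|\nabla(\zeta u)\|_{L^2}$.
Moreover, $\|k_\ell*g\|_{W^{1,\infty}}\leq C_\ell\|g\|_{L^2}$. By duality,
$\|k_\ell*(\zeta u)\|_{L^2}\leq C_\ell\|\zeta\|_{W^{1,\infty}}\cN$.

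(iii) It is enough to consider smooth $\varphi$. The function
$\varphi_t=\varphi\circ\Phi_{0,t}$ satisfies $D_t\varphi_t=0$. Hence
$\int H\varphi_t$ is constant and
$\frac d{dt}\int h\varphi_t=\int h(v-V)\cdot\nabla\varphi_t$. Bounded test
functions are allowed in \eqref{eq:cont} because $hv\in L^1$. Now integrate
in time and take the supremum. \proofqed

\section{Distance estimates}\label{sec:dist}

The following proposition holds at each fixed time and for every $f\in\cX$.
It requires no smallness.

\begin{proposition}\label{prop:static}
There are constants $c,C,\Lambda>0$ such that
\begin{equation}\label{eq:upper}
 |\cH(t,f)|+|\cR(t,f)-\cR(t,H)|\leq C\,\cE(t,f)
\end{equation}
and
\begin{equation}\label{eq:lower}
 \cZ(t,f):=\cH(t,f)+\Lambda\,\cN(t,f)^2\geq c\bigl(\cE(t,f)+\cN(t,f)^2\bigr).
\end{equation}
\end{proposition}

In the proof we suppress $t$ and write $\Omega^c=\R^d\setminus\Omega_t$.

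\subsection{Complete wetting}

\proofheading{Proof of Proposition~\ref{prop:static} for $\theta=0$}
The gradient of $H$ vanishes on $\Gamma$, so $\nabla H$ and $A\nabla H$ are
Lipschitz on $\R^d$. They can therefore be integrated by parts against $u$
without boundary terms. Since $q=-\Delta H$ in $\Omega$ and $u=f$ in
$\Omega^c$,
\[
 \cH=\frac12\int|\nabla u|^2+\int\nabla H\cdot\nabla u-\int qu
 =\frac12\int|\nabla u|^2-\int_{\Omega^c}qf.
\]
Thus $|\cH|\leq C\cE$. By \eqref{eq:qneg},
$\cH\geq\frac12\|\nabla u\|_{L^2}^2+c\int_{\Omega^c}f$. Together with
Lemma~\ref{lem:N}(ii) for $\zeta=1$, this proves \eqref{eq:lower}.

Expanding the quadratic functional $\cR$ around $H$, we find
\begin{align*}
 \cR(f)-\cR(H)
 &=\frac12\int\bigl(-\nabla u\cdot A\nabla u+Bu^2\bigr)
 +\int u\bigl(\divg(A\nabla H)+BH-D_tq\bigr)\\
 &=\frac12\int\bigl(-\nabla u\cdot A\nabla u+Bu^2\bigr)-\int_{\Omega^c}fD_tq.
\end{align*}
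The second equality is \eqref{eq:c1}. Each term is bounded by $C\cE$.
\proofqed

\subsection{Partial wetting}

Let $\theta>0$. Write $\chi=\chi_f$ and
\[
 \xi=\nabla\tH,\qquad w=\nabla f-\chi\xi,\qquad
 P=|\chi-\chi_H|\,|\tH|,\qquad Q=f^2-2f\tH+H^2.
\]
Note that $w=0$ almost everywhere on $\{f=0\}$. We have $Q=u^2$ in $\Omega$
and $Q=u^2+2f|\tH|$ in $\Omega^c$. Therefore
\[
 \cE=\int|w|^2+P+Q.
\]
Since $\tH$ is positive in $\Omega$ and negative outside $\overline\Omega$,
we also have $(\chi-\chi_H)\tH=-P$. Direct calculation now gives
\begin{equation}\label{eq:alg}
\begin{gathered}
 \nabla u=w+(\chi-\chi_H)\xi,\qquad\nabla Q=2(f-\tH)w+2P\xi,\\
 \chi(f-\tH)^2=Q+(\chi-\chi_H)\tH^2.
\end{gathered}
\end{equation}

\proofheading{Proof of \eqref{eq:upper} for $\theta>0$}
Put $\vartheta=\frac12(\theta^2-|\xi|^2)$. Pointwise,
\begin{equation}\label{eq:calib}
 \frac12|\nabla f|^2+\frac{\theta^2}2\chi-\xi\cdot\nabla f
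 =\frac12|w|^2+\chi\vartheta.
\end{equation}
Since $\int\xi\cdot\nabla f=\int qf$, and since $w=0$ when $f=H$, we obtain
\begin{equation}\label{eq:H1}
 \cH=\frac12\int|w|^2+\int(\chi-\chi_H)\vartheta.
\end{equation}
The function $\vartheta$ is smooth, bounded and zero on $\Gamma$. Hence
$|(\chi-\chi_H)\vartheta|\leq CP$, and $|\cH|\leq C\cE$.

For the remainder, substitute the identities
\[
 \nabla f\cdot A\nabla f=w\cdot Aw+2\nabla f\cdot A\xi-\chi\,\xi\cdot A\xi,
 \qquad f^2=Q-H^2+2f\tH
\]
into \eqref{eq:T}, and integrate the term $\nabla f\cdot A\xi$ by parts. The
result is
\[
 \cR(f)=\frac12\int\bigl(-w\cdot Aw+B(Q-H^2)\bigr)+\int fg_1+\int\chi g_2,
\]
where
\[
 g_1=\divg(A\xi)+B\tH-D_tq,\qquad
 g_2=\tfrac12\bigl(\xi\cdot A\xi+\theta^2\divg V\bigr).
\]
Both functions are smooth and compactly supported. By
Lemma~\ref{lem:compat}, $g_1=0$ on $\overline\Omega$ and $g_2=0$ on $\Gamma$.
Thus $|g_1|+|g_2|\leq C|\tH|$. Subtracting the same formula for $f=H$, we get
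\[
 \cR(f)-\cR(H)=\frac12\int\bigl(-w\cdot Aw+BQ\bigr)
 +\int_{\Omega^c}fg_1+\int(\chi-\chi_H)g_2.
\]
The right side is bounded in absolute value by $C\int(|w|^2+Q+P)$. \proofqed

The lower bound rests on two lemmas. The first concerns the region away
from the contact line.

\begin{lemma}\label{lem:far}
For all $r,\delta\in(0,1)$,
\[
 \int_{\{|\tH|>r\}}Q+\int_{\{\tH>r\}}P+\int_{\{\tH<-r\}}f
 \leq\delta\,\cE+C_{r,\delta}\,\cN^2.
\]
\end{lemma}
\proofheading{Proof}Let $\zeta$ be a Lipschitz function of $\tH$, equal to
$1$ where $|\tH|\geq r$ and to $0$ where $|\tH|\leq r/2$. On its support
$|\chi-\chi_H|\leq2P/r$. The first identity in \eqref{eq:alg} therefore gives
$\|\nabla(\zeta u)\|_{L^2}^2\leq C_r\cE$. By Lemma~\ref{lem:N}(ii),
\begin{equation}\label{eq:faru}
 \int_{\{|\tH|>r\}}u^2\leq C_r\ell^2\cE+C_{r,\ell}\,\cN^2.
\end{equation}
On $\{\tH>r\}$ we have $Q=u^2$ and $P\leq u^2/r$. On $\{\tH<-r\}$ we have
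$u=f$, and for every $\kappa>0$,
\[
 f\leq\kappa\chi+\kappa^{-1}f^2\leq\kappa r^{-1}P+\kappa^{-1}u^2,
 \qquad Q\leq u^2+Cf.
\]
Choose first $\kappa$ and then $\ell$ small, and apply \eqref{eq:faru}.
\proofqed

The second lemma gains a small factor near the contact line.

\begin{lemma}\label{lem:near}
For all sufficiently small $r>0$,
\[
 \int_{\{|\tH|\leq2r\}}(P+Q)\leq Cr\int|w|^2+\frac Cr\int_{\{\tH>r\}}Q,
\]
where $C$ is independent of $r$.
\end{lemma}
\proofheading{Proof}Let $R=4r$ be so small that $R<\frac14$ and
$|\xi|\geq\theta/2$ on $\{|\tH|\leq2R\}$. Define a Lipschitz function by
\[
 \beta(y)=\begin{cases}
 (1+y/R)^2,&-R\leq y\leq R,\\
 4(2-y/R),&R\leq y\leq2R,\\
 0,&\text{otherwise},
 \end{cases}
\]
and evaluate $\beta$ and $\beta'$ at $\tH$. The function $Q$ belongs to
$W^{1,1}(\R^d)$, and the field $\beta\xi$ is Lipschitz with compact support.
Pair the formula for $\nabla Q$ in \eqref{eq:alg} with $\beta\xi$ and
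integrate by parts. This yields
\begin{equation}\label{eq:hardy}
 2\int\beta P|\xi|^2+\int Q\bigl(\beta'|\xi|^2+\beta\Delta\tH\bigr)
 =-2\int\beta\,(f-\tH)\,w\cdot\xi.
\end{equation}
On $(-R,R)$ we have $\beta'\geq\beta/R$. After decreasing $R$ if necessary,
it follows that
\[
 \beta'|\xi|^2+\beta\Delta\tH\geq\frac{\theta^2\beta}{8R}
 -\frac CR\mathbf1_{\{\tH>R\}}.
\]
On the support of $\beta$, the last identity in \eqref{eq:alg} gives
$\chi(f-\tH)^2\leq2R(P+Q/R)$. Since $w=\chi w$, \eqref{eq:hardy} implies
\[
 \int\beta\Bigl(P+\frac QR\Bigr)
 \leq CR^{1/2}\int\beta\Bigl(P+\frac QR\Bigr)^{1/2}|w|
 +\frac CR\int_{\{\tH>R\}}Q.
\]
Apply Young's inequality, and recall that $\beta\leq4$ everywhere and
$\beta\geq\frac14$ on $\{|\tH|\leq2r\}$. \proofqed

\proofheading{Proof of \eqref{eq:lower} for $\theta>0$}
Let $\zeta\in[0,1]$ be a smooth function of $\tH$, equal to $1$ where
$\tH\leq-2r$ and to $0$ where $\tH\geq-r$. On its support $\chi_H=0$. Using
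\eqref{eq:calib} there, we rewrite \eqref{eq:H1} as
\[
 \cH=\int(1-\zeta)\Bigl(\frac12|w|^2+(\chi-\chi_H)\vartheta\Bigr)
 +\int\zeta\Bigl(\frac12|\nabla f|^2+\frac{\theta^2}2\chi\Bigr)
 +\int f\divg(\zeta\xi).
\]
In $\Omega^c$ we have $|w|^2+P\leq2|\nabla f|^2+C\chi$. Hence there is
$c_0\in(0,\frac12]$, independent of $r$, such that
\[
 \frac12|\nabla f|^2+\frac{\theta^2}2\chi\geq c_0(|w|^2+P)
 \qquad\text{in }\Omega^c.
\]
Together with $|(\chi-\chi_H)\vartheta|\leq CP$, this gives
\[
 \cH\geq c_0\cE-C\int Q-C\int_{\{\tH>-2r\}}P-C_r\int_{\{\tH<-r\}}f,
\]
with $C$ independent of $r$. By Lemmas~\ref{lem:near} and~\ref{lem:far},
\[
 \cH\geq(c_0-Cr-C_r\delta)\,\cE-C_{r,\delta}\,\cN^2.
\]
Choose $r$ and then $\delta$ so that the first coefficient is at least
$c_0/2$, and take $\Lambda=C_{r,\delta}+1$. This completes the proof of
Proposition~\ref{prop:static}. \proofqed

\section{Uniqueness and continuous dependence}\label{sec:uniq}

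\subsection{Propagation of the distance}

\proofheading{Proof of Theorem~\ref{thm:main}}
We abbreviate $\cH(t,h(t))$ to $\cH(t)$, and likewise for $\cE$, $\cN$ and
$\cZ$. Taking $V=0$ in \eqref{eq:diss} shows that $E(h(t))$ is essentially
bounded, and hence so are these four quantities. The mass of $h$ is
conserved. Now let $V=-\nabla q$ and set
\[
 \cD(t)=\int_0^t\!\!\int h|v-V|^2.
\]
Testing \eqref{eq:cont} with $q$ gives
\[
 -\int qh\,\Big|_0^t=\int_0^t\!\!\int\bigl(hv\cdot V-h\,\partial_tq\bigr).
\]
Add this to \eqref{eq:diss}. Since $|V|^2-\partial_tq=-D_tq$, we obtain
\[
 \cF(t,h(t))+e(t)+\frac12\cD(t)
 \leq\cF(0,h_0)+\int_0^t\bigl(\cR(s,h(s))+K_V\,e\bigr)ds
\]
for almost every $t$. Subtract \eqref{eq:FR} for $H$ and apply
Proposition~\ref{prop:static}. This gives
\begin{equation}\label{eq:G1}
 \cH(t)+e(t)+\frac12\cD(t)\leq\cH(0)+C\int_0^t(\cZ+e)\,ds.
\end{equation}
Lemma~\ref{lem:N}(iii) gives $|\cN'|\leq C(M\cD')^{1/2}$. By Young's
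inequality,
\begin{equation}\label{eq:G2}
 \Lambda\cN(t)^2\leq\Lambda\cN(0)^2+\frac14\cD(t)+C\int_0^t\cN^2\,ds.
\end{equation}
Adding \eqref{eq:G1} and \eqref{eq:G2}, and using \eqref{eq:lower}, we find
\[
 \cZ(t)+e(t)+\frac14\cD(t)\leq\cZ(0)+C\int_0^t(\cZ+e)\,ds.
\]
By \eqref{eq:upper} and Lemma~\ref{lem:N}(i), $\cZ(0)\leq C\cE(0)$. Gronwall's
lemma and \eqref{eq:lower} now prove \eqref{eq:main}. If $h_0=H(0)$, then
$h(t)=H(t)$ for almost every $t$, and for every $t$ by continuity in $L^1$.
\proofqed

\subsection{The one-dimensional problem}

In one dimension, weak solutions are usually formulated with the flux
$hh_{xxx}$ on the positivity set. The next lemma shows that such a solution
satisfies the second relation in \eqref{eq:weak}, with $v=h_{xxx}$, whenever
it has the correct contact angle. For $\theta=0$, the angle condition is
automatic if $h(t)\in C^1(\R)$.

\begin{lemma}\label{lem:1d}
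Let $d=1$ and $f\in\cX$. Suppose that $f\in H^3_{\rm loc}(\{f>0\})$ and
$\int_{\{f>0\}}ff_{xxx}^2<\infty$. Suppose also that $|f_x|\to\theta$ at each
finite endpoint of each component of $\{f>0\}$. Then, for all
$V\in C_c^\infty(\R)$,
\[
 \cT(f;V)=-\int_{\{f>0\}}ff_{xxx}V\,dx.
\]
\end{lemma}
\proofheading{Proof}On a component $(a,b)$, put
$S=ff_{xx}-\frac12f_x^2+\frac12\theta^2$. Then $S_x=ff_{xxx}\in L^1(a,b)$. If
$a$ is finite, $S$ therefore has a limit at $a$, and this limit equals that
of $ff_{xx}$. Near $a$ we have $f\leq C(x-a)$. If the limit were nonzero,
$f_{xx}$ would have a fixed sign near $a$ and satisfy
$|f_{xx}|\geq c/(x-a)$. This contradicts the boundedness of $f_x$. So $S$
vanishes at the finite endpoints, as do $ff_x$ and $f^2$. Integration by
parts gives
\[
 -\int_a^bff_{xxx}V=\int_a^bSV_x
 =\frac12\int_a^b\bigl(-3f_x^2V_x+f^2V_{xxx}+\theta^2V_x\bigr).
\]
Sum over the components, and note that $A_V=3V_x$. \proofqed

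\proofheading{Proof of Corollary~\ref{cor:1d}}
We use the existence and regularity theorems of Giacomelli and Kn\"upfer
\cite{GK} in the following form. For $h_0$ as in the corollary, problem
\eqref{eq:TF}--\eqref{eq:ND} has a solution on some interval $[0,T]$ that is
smooth up to the contact points and up to $t=0$. This solution is classical
in the sense of Definition~\ref{def:classical}. By Theorem~\ref{thm:main},
every dissipative solution equals it. At least one dissipative solution
exists by Theorem~\ref{thm:JKO}(i), which is proved independently in
Section~\ref{sec:JKO}. \proofqed

\subsection{Greenspan's slip model}\label{sub:green}

Let $d\leq3$ and $\mu(h)=1+bh^2$ with $b>0$. Up to scaling, Greenspan's model
\cite{Gr} is
\begin{equation}\label{eq:green}
 \partial_th+\divg\bigl(h\mu(h)\nabla\Delta h\bigr)=0.
\end{equation}
Classical solutions are defined as before, with \eqref{eq:green} in place of
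\eqref{eq:TF}. Weak solutions are defined by Definition~\ref{def:weak}(i),
with $h|v|^2$ and $hv\cdot V$ replaced by $h|v|^2/\mu(h)$ and
$hv\cdot V/\mu(h)$. Equation \eqref{eq:cont} is unchanged.

\begin{proposition}
Let $H$ be a classical solution and $h$ a weak solution of \eqref{eq:green}.
Then $\cE(t,h(t))\leq C\cE(0,h_0)$ for almost every $t\in[0,T]$. The constant
now depends also on $b$ and on an upper bound for $E(h_0)$.
\end{proposition}
\proofheading{Proof}If $\theta=0$, let $\tH$ be any smooth, compactly
supported extension of $H$ from $\overline{\Omega_t}$. In both cases keep $q$
as in Section~\ref{sub:ext}, and take $V=-\mu(\tH)\nabla q$. The flow of $V$
transports $H$ and $\Gamma_t$. Sections~\ref{sec:prel} and~\ref{sec:dist} use
no other relation between $V$ and $q$, so their results remain valid.

Write $\mu=\mu(h)$. Add the two relations in \eqref{eq:weak}, in their
modified form, to \eqref{eq:cont} tested with $q$. This gives
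\[
 \cF(t,h(t))-\cF(0,h_0)\leq\int_0^t\Bigl(\cR(s,h)-\int\frac h\mu|v-V|^2
 -\int\frac h\mu\bigl(\mu-\mu(\tH)\bigr)(v-V)\cdot\nabla q\Bigr)ds.
\]
Since $(\mu-\mu(\tH))^2/\mu\leq C(h-\tH)^2$, the last spatial integral is
bounded in absolute value by
\[
 \frac12\int\frac h\mu|v-V|^2+C\int h(h-\tH)^2.
\]
We claim that $\int h(h-\tH)^2\leq C\cE$. Let $L=1+\sup|\tH|$ and $u=h-H$.
Where $h\leq2L$, the integrand is at most
$C(u^2+h|\tH|\mathbf1_{\Omega^c})$. Elsewhere it is at most $Cg^3$, with
$g=(h-L)_+$. On $\{h>L\}$ we have $|u|\geq\max\{1,g\}$, so
$\|g\|_{H^1}^2\leq C\cE$. Also $\|g\|_{H^1}\leq\|h\|_{H^1}\leq C$, by the
energy inequality and Nash's inequality. The embedding $H^1\subset L^3$ then
proves the claim.

Thus \eqref{eq:G1} holds with $e=0$ and $\cD=\int_0^t\!\int h|v-V|^2/\mu$.
Since $\int h\mu\leq C$, so does \eqref{eq:G2}. We conclude as before.
\proofqed

\section{The minimizing movement scheme}\label{sec:JKO}

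We return to \eqref{eq:TF} and put $t_k=k\tau$.

\subsection{One step of the scheme}

By Nash's inequality and Rellich's theorem, a subset of $\cX$ with bounded
mass, energy and second moment is bounded in $H^1$ and relatively compact in
$L^1\cap L^2$. Both $E$ and $W_2(\cdot,h_k)$ are lower semicontinuous for this
convergence. For the term containing $\chi_f$, this is Fatou's lemma. Hence
minimizers in \eqref{eq:JKO} exist. Comparison with $h_k$ gives
\begin{equation}\label{eq:basic}
 E(h_{k+1})\leq E(h_k),\qquad\sum_kW_2^2(h_{k+1},h_k)\leq2\tau E(h_0).
\end{equation}
Let $V$ be any smooth, compactly supported field, and write
$\phi=\Phi_{t_{k+1},t_k}$ and $f_k=\phi_\#h_k$. Comparison with $f_k$ gives
\begin{equation}\label{eq:comp}
 E(h_{k+1})+\frac1{2\tau}W_2^2(h_{k+1},h_k)
 \leq E(f_k)+\frac1{2\tau}\int|\phi(x)-x|^2h_k\,dx.
\end{equation}

\subsection{The error estimate}

\proofheading{Proof of Theorem~\ref{thm:JKO}(ii)}
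Take $V=-\nabla q$, and let $t_{k+1}\leq T$. We split one step into transport
and minimization.

\textit{Step 1: transport.} Along $s\mapsto(\Phi_{s,t_k})_\#h_k$, the weak
norm $\cN$ is constant by \eqref{eq:Ninv}. By \eqref{eq:FR} and
Proposition~\ref{prop:static}, the derivative of $\cZ$ along this curve is at
most $C\cZ$. Hence
\begin{equation}\label{eq:step1}
 \cZ(t_{k+1},f_k)\leq e^{C\tau}\cZ(t_k,h_k).
\end{equation}

\textit{Step 2: minimization.} Let $\gamma(dx,dy)$ be an optimal plan from
$h_k$ to $h_{k+1}$, and set
\[
 D_k=\frac1\tau\int|y-\phi(x)|^2\,d\gamma,\qquad\text{so that}\qquad
 \int|y-\phi(x)|\,d\gamma\leq(M\tau D_k)^{1/2}.
\]
Expanding $|y-x|^2$ around $\phi(x)$ in \eqref{eq:comp}, we get
\[
 E(h_{k+1})-E(f_k)\leq-\frac12D_k
 -\int(y-\phi(x))\cdot\frac{\phi(x)-x}\tau\,d\gamma.
\]
Taylor's formula for $q(t_{k+1},\cdot)$ gives
\[
 -\int q(t_{k+1})(h_{k+1}-f_k)\,dx
 \leq\int(y-\phi(x))\cdot V(t_{k+1},\phi(x))\,d\gamma+C\tau D_k.
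\]
Moreover, $|(\phi(x)-x)/\tau-V(t_{k+1},\phi(x))|\leq C\tau$. Adding the two
inequalities, we obtain for small $\tau$
\begin{equation}\label{eq:step2}
\begin{aligned}
 \cH(t_{k+1},h_{k+1})-\cH(t_{k+1},f_k)
 &\leq-\frac12D_k+C\tau(M\tau D_k)^{1/2}+C\tau D_k\\
 &\leq-\frac14D_k+C\tau^3.
\end{aligned}
\end{equation}

\textit{Step 3: the weak norm.} The plan $(\phi(x),y)_\#\gamma$ couples $f_k$
to $h_{k+1}$. Therefore
\[
 \cN(t_{k+1},h_{k+1})\leq\cN(t_{k+1},f_k)+C(M\tau D_k)^{1/2}.
\]
For small $\tau$, Young's inequality and \eqref{eq:Ninv} give
\begin{equation}\label{eq:step3}
 \Lambda\cN(t_{k+1},h_{k+1})^2\leq\Lambda\cN(t_{k+1},f_k)^2
 +C\tau\,\cN(t_k,h_k)^2+\frac14D_k.
\end{equation}

Combining \eqref{eq:step1}--\eqref{eq:step3} with \eqref{eq:lower}, we find
\[
 \cZ(t_{k+1},h_{k+1})\leq(1+C\tau)\,\cZ(t_k,h_k)+C\tau^3.
\]
Iteration gives $\cZ(t_k,h_k)\leq C(\cZ(0,h_0)+\tau^2)$.
Proposition~\ref{prop:static} and Lemma~\ref{lem:N}(i) finish the proof.
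\proofqed

\subsection{Construction of dissipative solutions}

\proofheading{Proof of Theorem~\ref{thm:JKO}(i)}
No classical solution is involved here. By \eqref{eq:basic},
\[
 W_2^2(h^\tau(t),h^\tau(s))\leq2E(h_0)(|t-s|+\tau).
\]
In particular, the second moments are bounded on bounded time intervals. We
use two standard facts from \cite[Sections~3.3 and~8.3]{AGS}. First, along a
subsequence, $h^\tau(t)$ converges narrowly for every $t$ to a curve $h(t)$
that is locally absolutely continuous for $W_2$. Second, this curve satisfies
\eqref{eq:cont} with a velocity $v$ such that, for every $t$,
\begin{equation}\label{eq:action}
 \int_0^t\!\!\int h|v|^2\leq\liminf_{\tau\to0}\frac1\tau
 \sum_{t_{k+1}\leq t}W_2^2(h_{k+1},h_k).
\end{equation}
By the compactness noted above, the convergence is strong in $L^1\cap L^2$
and weak in $H^1$, and $h$ is continuous in $L^1$. The functions
$E(h^\tau(t))$ are nonincreasing. By Helly's theorem we may assume that they
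converge for every $t$. We write the limit as $E(h(t))+e(t)$. Lower
semicontinuity gives $0\leq e\leq E(h_0)$.

Fix a test field $V$. By Lemma~\ref{lem:transport}, the right side of
\eqref{eq:comp} is at most
\[
 E(h_k)+\int_{t_k}^{t_{k+1}}\Bigl(\cT(h_k;V(s))
 +\frac12\int h_k|V(s)|^2\Bigr)ds+C\tau^2,
\]
where $C$ depends only on $V$ and $h_0$. Summing over $t_{k+1}\leq t$, we
obtain
\begin{equation}\label{eq:sum}
\begin{aligned}
 &E(h^\tau(t))+\frac1{2\tau}\sum_{t_{k+1}\leq t}W_2^2(h_{k+1},h_k)\\
 &\qquad\leq E(h_0)+\int_0^t\Bigl(\cT(h^\tau;V)
 +\frac12\int h^\tau|V|^2\Bigr)ds+C(1+t)\tau.
\end{aligned}
\end{equation}
At each fixed time, consider the functional
\[
 K_VE(f)-\cT(f;V)=\frac12\int\nabla f\cdot(K_VI+A_V)\nabla f
 +\theta^2(K_V-\divg V)\chi_f-B_Vf^2\,dx.
\]
The matrix $K_VI+A_V$ and the function $K_V-\divg V$ are nonnegative. The
functional is therefore lower semicontinuous under weak $H^1$ and strong
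$L^2$ convergence. It follows that
\[
 \limsup_{\tau\to0}\cT(h^\tau(s);V(s))\leq\cT(h(s);V(s))+K_V\,e(s)
 \qquad\text{for every }s.
\]
The integrand in \eqref{eq:sum} is uniformly bounded. Fatou's lemma and
\eqref{eq:action} now give \eqref{eq:diss}. This completes the proof of
Theorem~\ref{thm:JKO}. \proofqed

\end{document}
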